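# Covering semidefinite programs and ℓ_p regression are hard to approximate in parallel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Positive linear programs and packing semidefinite programs (SDPs) have width-independent approximation algorithms of polylogarithmic depth. Whether covering SDPs and mixed packing–covering SDPs have such algorithms has been open for over a decade. We prove that they do not, unless every problem in P can be solved in polylogarithmic space, which would imply EXP = PSPACE. This holds for approximation factors as large as $2^{(\log n)^{1-\delta}}$, even for rank-one matrices of polynomial width. It also holds for graph Laplacians. We prove the same hardness for $\ell_p$ regression for every rational $p\ge1$ other than $2$, and for $p=\infty$. The proof starts from the energy with clipped weights that underlies the relaxed Kačanov iteration of Diening, Fornasier, Tomasi and Wank.

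## 1. Introduction

### 1.1 The problem

Given rational positive semidefinite matrices $C_i$ and $C$, the *covering SDP* is

$$\min\Big\{\sum_i w_i \;:\; w\ge0,\ \sum_i w_iC_i\succeq C\Big\}. \tag{Cov}$$

Given also positive semidefinite matrices $P_i$, the *mixed packing–covering SDP* is

$$\min\Big\{\mu \;:\; w\ge0,\ \sum_i w_iP_i\preceq \mu I,\ \sum_i w_iC_i\succeq I\Big\}. \tag{Mix}$$

Its *width* is $\omega=\max_i\lambda_{\max}(C_i)/\lambda_{\max}(P_i)$. Taking every $P_i$ to be the scalar $1$ gives (Cov) with $C=I$. Taking every $C_i$ to be a scalar gives a *packing SDP*. Unlike the corresponding linear programs, these two special cases are not dual to each other.

Throughout, $n$ is the bit length of an instance and logarithms are to base 2. A *width-independent parallel solver* computes a $(1+\epsilon)$-approximation in depth $\mathrm{poly}(\log n,\log\omega,1/\epsilon)$. The problem is whether (Cov) and (Mix) have one.

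### 1.2 Previous results

**Positive programs.** Such solvers exist for packing and covering linear programs (Luby–Nisan [1]; most recently Diakonikolas–Kornowski [2]) and for mixed linear programs (Young [3]; Mahoney–Rao–Wang–Zhang [4]). They also exist for packing SDPs (Jain–Yao [5]; Peng–Tangwongsan–Zhang [6]; Allen-Zhu–Lee–Orecchia [7]).

The extension to (Mix) was posed in [4, 6]. Jambulapati, Lee, Li, Padmanabhan and Tian [8] announced a solver at STOC 2020. They later reported an error in the iteration bound and restated the question as open. Jambulapati et al. [9] call it a key open problem in structured optimization and note that even (Cov) is unresolved. Ovsiankin [10] records it as open in September 2026.

Known algorithms for (Cov) use a number of iterations polynomial in the width or in the size. For example, the width-independent method of Elbassioni and Makino [11] uses a number nearly linear in the matrix dimension.

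**Regression.** Least squares is in NC. For fixed $1<p<\infty$, an $\ell_p$ regression problem with $M$ rows can be solved with $\tilde O(M^{|p-2|/(2p+|p-2|)})$ linear system solves (Adil–Kyng–Peng–Sachdeva [12]; see [13] for a simpler reweighting scheme). For $p\ge2$, $M$ can be replaced by the number of columns (Jambulapati–Liu–Sidford [14]). For $p\in\{1,\infty\}$ and constant accuracy, $\tilde O(M^{1/3})$ solves suffice (see Ene–Vladu [15]).

**Lower bounds.** Solving positive linear programs *exactly* is P-complete (Trevisan–Xhafa [16]). Approximating *general* linear programs is P-hard (Serna [17]). Under quasi-polynomial reductions this remains true for a fixed polyhedron (Kalai–Raz–Regev [18]). These results do not cover multiplicative approximation of positive SDPs or of regression. To our knowledge, no standard complexity assumption was known to exclude a polylogarithmic-depth $1.01$-approximation for either.

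### 1.3 New results

Let $\mathsf{polyL}=\bigcup_c\mathsf{DSPACE}(\log^c n)$. We reduce from the P-complete circuit value problem.

Call a minimization problem **hard** if, for every $\delta\in(0,1)$, a deterministic polylogarithmic-space algorithm maps each circuit to an instance and two positive rationals $\tau,\tau'$ such that:

- $\tau'/\tau>2^{(\log n)^{1-\delta}}$;
- if the circuit outputs 1, then $\mathrm{OPT}\le\tau$;
- if the circuit outputs 0, then $\mathrm{OPT}\ge\tau'$.

**Theorem 1.** *Problem (Cov) is hard under either of the following restrictions.*

*(a) $C=I$ and $C_i=v_iv_i^{\top}$, where all entries of the $v_i$ have numerators and denominators of magnitude $n^{O(1)}$. In particular, the width is $n^{O(1)}$.*

*(b) Each $C_i$ is the Laplacian of an unweighted multigraph, and $C$ is the Laplacian of a single edge.*

**Theorem 2.** *Let $p\ge1$ be rational with $p\neq2$, or let $p=\infty$. Then both $\min_x\|Ax-b\|_p$ and $\min\{\|x\|_p:Ax=b\}$ are hard.*

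**Corollary 3.** *Suppose that one of these problems can be approximated within $2^{(\log n)^{1-\delta}}$, for some $\delta\in(0,1)$, in polylogarithmic space or by uniform circuits of polylogarithmic depth. Then $\mathsf P\subseteq\mathsf{polyL}$ and $\mathsf{EXP}=\mathsf{PSPACE}$.*

*In particular, unless $\mathsf{EXP}=\mathsf{PSPACE}$, neither (Cov) nor (Mix) has a width-independent parallel solver, whatever its dependence on $\epsilon$.*

The reductions have quasi-polynomial size, so we do not claim P-completeness under logspace reductions. The assumption $\mathsf P\not\subseteq\mathsf{polyL}$ is necessary for the space lower bound. Section 6 explains this and also treats randomized solvers.

### 1.4 Method and credit

Diening, Fornasier, Tomasi and Wank [19] write the $p$-Dirichlet energy as a minimum, over weights $a$, of the energy with density

$$\tfrac12a^{p-2}|\nabla v|^2+\big(\tfrac1p-\tfrac12\big)a^p .$$

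They clip the weights to keep the quadratic problem uniformly elliptic, and minimize alternately in $a$ and $v$.

We use these two half-steps as a reduction rather than as an algorithm. They show that choosing good weights is a covering problem in the semidefinite order (Section 2). Clipping from below then lets us cover the identity matrix with polynomial width (Section 5). The unclipped representation is older: see Chambolle–Lions [20], and Elfving [21] for the case $p=1$ in experimental design.

It remains to find a hard norm-minimization problem. We construct a flow problem that simulates a circuit through a hash tree (Sections 3 and 4). The construction uses Merkle's trees [22], Wegman and Carter's idea of one universal hash key per level [23], and reversible computation as in Bennett [24]. The use of local consistency checks to prove hardness for P is inspired by [18].

## 2. The relaxed energy as a covering constraint

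Let $B_i$ be finitely many real matrices with the same number of rows, and put $C_i=B_iB_i^\top$. For a block vector $z=(z_i)$, let $\|z\|_{p,2}$ be the $\ell_p$ norm of the sequence $(\|z_i\|_2)_i$. For a vector $b$, define

$$\rho_p=\min\Big\{\|z\|_{p,2}:\sum_iB_iz_i=b\Big\}. \tag{1}$$

For $1\le p<2$, the analogue of the energy in [19] is

$$\mathcal J(z,a)=\sum_i\Big(\tfrac12a_i^{p-2}\|z_i\|_2^2+\big(\tfrac1p-\tfrac12\big)a_i^p\Big).$$

Its minimizer over weights $a_i\ge\varepsilon>0$ is the clipped weight $a_i=\max(\varepsilon,\|z_i\|_2)$. Its minimizer over feasible $z$ is found by solving a linear system with matrix $\sum_i a_i^{2-p}C_i$.

**Lemma 4.** *Let $1\le p<2$ and $q=p/(2-p)$.*

*(i) If $\sum_iB_iz_i=b$, $\varepsilon\ge0$ and $a_i=\max(\varepsilon,\|z_i\|_2)$, then*
$$\|z\|_{p,2}^p\sum_ia_i^{2-p}C_i\succeq bb^\top .$$

*(ii) $\min\{\|w\|_q: w\ge0,\ \sum_iw_iC_i\succeq bb^\top\}=\rho_p^2$.*

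*Proof.* (i) For any vector $f$, Cauchy–Schwarz gives

$$(b^\top f)^2=\Big(\sum_{i:z_i\ne0}\langle z_i,B_i^\top f\rangle\Big)^2\le\Big(\sum_{i:z_i\neq0}a_i^{p-2}\|z_i\|_2^2\Big)\Big(\sum_ia_i^{2-p}f^\top C_if\Big).$$

The first factor is at most $\|z\|_{p,2}^p$, because $a_i\ge\|z_i\|_2$ and $p<2$.

(ii) Let $z$ be feasible. By (i) with $\varepsilon=0$, the weights $w_i=\|z\|_{p,2}^p\|z_i\|_2^{2-p}$ are feasible. They satisfy $\|w\|_q=\|z\|_{p,2}^2$.

Conversely, suppose $W=\sum_iw_iC_i\succeq bb^\top$. Then $b\perp\ker W$, so $b=Wy$ for some $y$. From $(b^\top y)^2\le y^\top Wy=b^\top y$ we get $y^\top Wy\le1$. The Kačanov step $z_i=w_iB_i^\top y$ satisfies $\sum_iB_iz_i=b$. By Hölder's inequality,

$$\|z\|_{p,2}^p=\sum_iw_i^{p/2}\big(w_i\|B_i^\top y\|_2^2\big)^{p/2}\le\|w\|_q^{p/2}(y^\top Wy)^{p/2}\le\|w\|_q^{p/2}.\qquad\blacksquare$$

## 3. From a circuit to a graph with edge classes

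A circuit has wires $1,\dots,N$. Each wire is a constant or the NAND of two earlier wires, and wire $N$ is the output. By prepending constants we may assume that $N=2^m$, with $m$ larger than any given constant.

For integers $h,k\ge1$, put

$$\ell=hk,\qquad Q=2^{4\ell},\qquad K=Q^{mh}.$$

**Proposition 5.** *In space $O(h^2mk)$ one can construct an integer $1\le T\le12Nmh$, an undirected multigraph with a source and a sink in the same component, and a partition of its edges into classes, with the following properties.*

*(Y) If the circuit outputs 1, there are $K$ edge-disjoint source–sink paths whose union meets exactly $TK/Q$ classes, in exactly $Q$ edges each.*

*(N) If the circuit outputs 0, there is a vertex set $U$ containing the source but not the sink such that*

$$\max_i c_i\le Q\,2^{-\ell},\qquad \sum_ic_i\le TK\,2^k, \tag{2}$$

*where $c_i$ is the number of edges of class $i$ with exactly one end in $U$.*

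The idea is to run the circuit once for every hash key, storing only a short digest of the memory. A path can leave the true computation by exploiting a hash collision. However, the true paths share their edge classes, whereas the collisions are spread thinly over many classes.

*Proof.*

**Step 1: a reversible program.** We use a memory $x\in\{0,1\}^N$ and two one-bit registers $r_1,r_2$, all initially zero. An *instruction* consists of an address $a$ and a permutation $\pi$ of $\{0,1\}^3$, applied to $(x_a,r_1,r_2)$.

Process the wires in order. If wire $c$ is the constant 1, flip $x_c$. If it is the NAND of wires $a$ and $b$, execute

$$r_1\mathrel{\oplus}=x_a;\quad r_2\mathrel{\oplus}=x_b;\quad x_c\mathrel{\oplus}=\mathrm{NAND}(r_1,r_2);\quad r_1\mathrel{\oplus}=x_a;\quad r_2\mathrel{\oplus}=x_b.$$

Finish with $r_1\mathrel{\oplus}=x_N$. There are at most $6N$ instructions, and the final value of $r_1$ is the output of the circuit.

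**Step 2: the hash tree.** A *key vector* $\kappa$ consists of keys $\kappa_{j,\mu}\in\{0,1\}^{4\ell}$ for $1\le j\le m$ and $1\le\mu\le h$. Each key has $Q$ possible values, and there are $K$ key vectors.

Put $\ell_\mu=2\ell-\mu k$, so that $\ell_0=2\ell$ and $\ell_h=\ell$. Let

$$\varphi_{j,\mu}:\mathbb F_2^{\ell_{\mu-1}}\to\mathbb F_2^{\ell_\mu}$$

be the linear map whose matrix has bit number $\alpha+\beta$ of $\kappa_{j,\mu}$ in position $(\alpha,\beta)$. For fixed $u\ne u'$ and a uniformly random key,

$$\Pr[\varphi_{j,\mu}(u)=\varphi_{j,\mu}(u')]=2^{-\ell_\mu}. \tag{3}$$

Indeed, let $\beta_0$ be the last nonzero position of $u-u'$. Coordinate $\alpha$ of $\varphi_{j,\mu}(u-u')$ is key bit $\alpha+\beta_0$ plus a sum of earlier key bits. These coordinates are therefore independent and uniform.

Place the memory cells at the leaves of a complete binary tree of height $m$. The *digest* of leaf $a$ is $x_a0^{\ell-1}$. For a node at height $j\ge1$:

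- its *stage-0 value* is the concatenation of its children's digests;
- its *stage-$\mu$ value* is $\varphi_{j,\mu}$ applied to its stage-$(\mu-1)$ value;
- its *digest* is its stage-$h$ value.

The stage-$(\mu-1)$ value uses only keys of smaller heights and the keys $\kappa_{j,1},\dots,\kappa_{j,\mu-1}$. Hence:

> **(I)** For fixed memory contents, the stage-$(\mu-1)$ value of a node at height $j$ does not depend on $\kappa_{j,\mu}$.

**Step 3: layouts.** A *layout* is a list of fields, each reserved for a register or for one of the values above. A *state* of a layout fills its fields with arbitrary bit strings of the right lengths. Layout 0 consists of the root digest and the registers.

Each instruction contributes $2mh$ steps, and each step produces the next layout. Let $v_j$ be the ancestor at height $j$ of the addressed leaf $v_0$.

- The $mh$ *opening steps* run through $j=m,\dots,1$ and, for each $j$, through $\mu=h,\dots,1$. Such a step replaces the field for the stage-$\mu$ value of $v_j$ by a field for its stage-$(\mu-1)$ value. A stage-0 field is also regarded as two fields, for the children's digests.
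- The $mh$ *closing steps* undo these replacements in reverse order.

After the opening steps, the layout consists of the digest of $v_0$, the digests of the siblings of $v_0,\dots,v_{m-1}$, and the registers. The instruction's permutation $\pi$ acts on the states of this layout through the first bit of the field of $v_0$ and the two registers.

Let $T\le12Nmh$ be the total number of steps. Step $t$ passes from layout $t-1$ to layout $t$. Of these two layouts, the *long* one has a stage-$(\mu-1)$ field where the *short* one has a stage-$\mu$ field. Call the corresponding key $\kappa_{j,\mu}$ the *active key* of the step.

Write a state of the long layout as $e=(u,o)$, where $u$ is the stage-$(\mu-1)$ field and $o$ is everything else. Then $\bar e=(\varphi_{j,\mu}(u),o)$ is a state of the short layout.

**Step 4: the graph.** The vertices are the triples $(\kappa,t,\sigma)$, where $0\le t\le T$ and $\sigma$ is a state of layout $t$. For every $\kappa$, every step $t$ and every state $e$ of its long layout, there is an edge $(\kappa,t,e)$ with these ends:

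| Type of step $t$ | Long end | Short end |
|---|---|---|
| opening | $(\kappa,t,e)$ | $(\kappa,t-1,\bar e)$ |
| first closing step of an instruction | $(\kappa,t-1,\pi^{-1}e)$ | $(\kappa,t,\bar e)$ |
| any other closing step | $(\kappa,t-1,e)$ | $(\kappa,t,\bar e)$ |

For given $\kappa$ and $t$, an edge is determined by its long end.

Merge all vertices $(\kappa,0,\mathbf 0)$ into the source. Merge all vertices $(\kappa,T,\sigma)$ in which $\sigma$ has $r_1=1$ into the sink.

The *class* of the edge $(\kappa,t,(u,o))$ is

$$(t,\kappa^-,u),$$

where $\kappa^-$ is $\kappa$ with the active key of step $t$ deleted. Thus the active key and $o$ both vary within a class.

A state has at most $(m+1)\ell+2$ bits, and a key vector has $4\ell mh$ bits. The ends and class of an edge are computed from its name and one instruction, without evaluating the circuit. So the graph can be listed in space $O(h^2mk)$.

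**Step 5: the true paths.** Let $\sigma_t(\kappa)$ be layout $t$ filled with the values that actually occur when the program runs with key vector $\kappa$. After an opening step, use the memory and registers from before the current instruction. After a closing step, use those from after it. Since the hashes are linear, $\sigma_0(\kappa)=\mathbf 0$.

For every $\kappa$ and $t\ge1$, an edge joins $(\kappa,t-1,\sigma_{t-1}(\kappa))$ to $(\kappa,t,\sigma_t(\kappa))$. We call it the *true edge*. Its existence is immediate from Step 2, except at the first closing step of an instruction. There the instruction changes only the addressed cell and the registers, so it leaves all sibling digests unchanged. Hence $e=\pi\sigma_{t-1}(\kappa)$ holds the actual values after the instruction, and $\bar e=\sigma_t(\kappa)$.

The memory contents never depend on $\kappa$. By (I), the true edge of step $t$ therefore has the form

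$$\big(\kappa,\ t,\ (u^*(t,\kappa^-),\,o^*(t,\kappa))\big). \tag{4}$$

The part $o^*$ may depend on the active key, but $u^*$ does not.

The source and sink are always connected. Under the all-zero key vector, every memory has root digest zero. So we may follow the true edges up to the last instruction and then execute that instruction as though $x_N=1$.

**Step 6: proof of (Y).** If the output is 1, the true edges for each $\kappa$ form a source–sink path. These $K$ paths are edge-disjoint. There are $TK/Q$ pairs $(t,\kappa^-)$. By (4), the $Q$ true edges belonging to one pair all lie in the class $(t,\kappa^-,u^*(t,\kappa^-))$. Different pairs give different classes.

**Step 7: proof of (N).** Let $U$ consist of all vertices $(\kappa,t,\sigma_t(\kappa))$. It contains the source. Since the output is 0, it does not contain the sink.

If the long end of an edge lies in $U$, the edge is a true edge, and both its ends lie in $U$. So a cut edge $(\kappa,t,(u,o))$ is not a true edge and has its short end in $U$. This means

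$$o=o^*(t,\kappa),\qquad u\ne u^*(t,\kappa^-),\qquad\varphi_{j,\mu}(u)=\varphi_{j,\mu}(u^*(t,\kappa^-)).$$

Fix a class $(t,\kappa^-,u)$. This fixes both $u$ and $u^*$. If $u=u^*$, the class has no cut edge. Otherwise each value of the active key gives at most one cut edge, and gives one only if it makes $u$ and $u^*$ collide. By (3), the class has at most $Q2^{-\ell_\mu}\le Q2^{-\ell}$ cut edges.

Summing over the $2^{\ell_{\mu-1}}$ values of $u$ gives at most $Q2^k$ cut edges for each pair $(t,\kappa^-)$. There are $TK/Q$ pairs, which proves (2). ∎

## 4. The norm gap and Laplacian programs

Fix a rational $p\in[1,2)$ with conjugate exponent $p'$. Put

$$\gamma=\frac1p-\frac12=\frac12-\frac1{p'}>0,\qquad h=\Big\lceil\frac{3}{2\gamma}\Big\rceil .$$

Apply Proposition 5 and orient the edges arbitrarily. Let $B_i$ be the signed vertex–edge incidence matrix of class $i$, and let $b=e_{\rm source}-e_{\rm sink}$. Then (1) asks for a unit flow of least $\|\cdot\|_{p,2}$ norm. Its value is finite because the source and sink are connected. Define

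$$\theta=T^{1/p}K^{-1/p'}Q^{-\gamma},\qquad\Gamma=2^k/T.$$

**Lemma 6.** *If the circuit outputs 1, then $\rho_p\le\theta$. If it outputs 0, then the indicator vector $f$ of $U$ satisfies*

$$b^\top f=1,\qquad\big\|(B_i^\top f)_i\big\|_{p',2}\le\frac1{\Gamma\theta}, \tag{5}$$

*and consequently $\rho_p\ge\Gamma\theta$.*

*Proof.* In the first case, send flow $1/K$ along each path in (Y). The norm of this flow is $(TK/Q)^{1/p}\sqrt Q/K=\theta$.

In the second case, $\|B_i^\top f\|_2^2=c_i$. By (2),

$$\big\|(B_i^\top f)_i\big\|_{p',2}\le\Big(\sum_ic_i\Big)^{1/p'}\big(\max_ic_i\big)^{\gamma}\le(TK2^k)^{1/p'}(Q2^{-hk})^{\gamma}.$$

This also holds for $p'=\infty$. Multiplying the right side by $\theta$ gives $T\,2^{k/p'-\gamma hk}$. This is at most $T2^{-k}$, because $1/p'\le\frac12$ and $\gamma h\ge\frac32$. This proves (5).

Finally, every feasible $z$ satisfies $1=\sum_i\langle z_i,B_i^\top f\rangle\le\|z\|_{p,2}/(\Gamma\theta)$. ∎

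**Choice of $k$.** Given $\delta$, let $E=\lceil1/\delta\rceil+1$ and $k=m^E$. Since $h$ is a constant, every instance built below is computable in space $(mk)^{O(1)}=(\log N)^{O(1)}$ and has $\log n=O(mk)=O(m^{E+1})$. Since $(E+1)(1-\delta)<E$,

$$(\log n)^{1-\delta}=o(k),\qquad\text{whereas}\qquad\log\Gamma=k-O(m).$$

To prove hardness, it therefore suffices to give thresholds with $\tau'/\tau=\Omega(\Gamma)$.

*Proof of Theorem 1(b).* Take $p=1$, so that $\theta=T2^{-2\ell}$ is rational. The matrix $B_iB_i^\top$ is the Laplacian of class $i$, and $bb^\top$ is the Laplacian of a single source–sink edge. By Lemma 4(ii), the value of (Cov) is $\rho_1^2$. By Lemma 6, we may take $\tau=\theta^2$ and $\tau'=\Gamma^2\theta^2$. ∎

## 5. Regression and rank-one programs

### 5.1 Removing the blocks

Delete the sink row from $b$ and from every $B_i$, and list the source first, so that $b=e_1$. This does not change the feasible flows, because the deleted equation is minus the sum of the others. It does not change (5), because $f$ vanishes at the sink.

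Pad the $B_i$ with zero columns so that each has $d$ columns, where $d\ge2$ is a power of two and $\log d=O(mk)$.

We use the standard embedding of $\ell_2$ into $\ell_p$ by four-wise independent signs (see Berger [25]). Let $D=d^4$. Index the rows of $H\in\{\pm1\}^{D\times d}$ by the polynomials $P$ of degree at most 3 over $\mathbb F_d$, and the columns by $\xi\in\mathbb F_d$. Let $H_{P,\xi}$ be $-1$ raised to the first binary coordinate of $P(\xi)$. A representation of $\mathbb F_d$ can be found by exhaustive search in space $O(\log d)$.

The entries of a random row are four-wise independent uniform signs. Hence $H^\top H=DI$. Moreover, a random coordinate $X$ of $Hz$ satisfies $\mathbb EX^2=\|z\|_2^2$ and $\mathbb EX^4\le3\|z\|_2^4$. Hölder's inequality gives $\mathbb EX^2\le(\mathbb E|X|)^{2/3}(\mathbb EX^4)^{1/3}$, so $\mathbb E|X|\ge\|z\|_2/\sqrt3$. Thus

$$\|z\|_2/\sqrt3\le D^{-1/p}\|Hz\|_p\le\|z\|_2\qquad(1\le p\le2). \tag{6}$$

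Let $Ax=e_1$ denote the following integer system in the unknowns $x_i\in\mathbb R^D$:

$$\sum_iB_iH^\top x_i=e_1,\qquad(DI-HH^\top)x_i=0\quad\text{for all }i. \tag{7}$$

Its solutions are exactly the vectors $x_i=Hz_i/D$ with $\sum_iB_iz_i=e_1$. In particular, it is feasible.

Put $\beta_p=\min\{\|x\|_p:Ax=e_1\}$ and $\theta'=D^{-1/p'}\theta$. By (6) and Lemma 6,

$$\text{output }1\ \Rightarrow\ \beta_p\le\theta',\qquad\qquad\text{output }0\ \Rightarrow\ \beta_p\ge\Gamma\theta'/\sqrt3. \tag{8}$$

### 5.2 Proof of Theorem 2

Let $1\le p<2$. By rounding logarithms up, compute a power of two $\tau\in[\theta',4\theta']$, and set $\tau'=\Gamma\tau/7$. Since $4\sqrt3<7$, (8) shows that the constrained problem is hard for the exponent $p$.

By duality of norms,

$$\min\{\|A^\top F\|_{p'}:F_1=1\}=1/\beta_p.$$

The left side is an unconstrained regression problem in $F_2,F_3,\dots$. Apply the construction to the negated circuit and use the thresholds $1/\tau'$ and $1/\tau$. This shows that unconstrained regression is hard for the exponent $p'$, which ranges over $\infty$ and all rationals greater than 2.

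It remains to convert each form into the other. For any norm and any matrix $A$ with pseudoinverse $A^+$,

$$\min_y\|Ay-b\|=\min\{\|x\|:(I-AA^+)x=(I-AA^+)b\}.$$

If $Ax=b$ is feasible, then also

$$\min\{\|x\|:Ax=b\}=\min_y\|(I-A^+A)y+A^+b\|.$$

To compute $A^+$, write the characteristic polynomial of $A^\top A$ as $c\lambda^j(1-\lambda\psi(\lambda))$ with $c\ne0$. Then $A^+=\psi(A^\top A)A^\top$. Characteristic polynomials and matrix powers are computable in NC [26]. So both conversions take polylogarithmic space and increase the size only polynomially. ∎

### 5.3 Proof of Theorem 1(a)

Take $p=1$, so that $\theta'=\theta=T2^{-2\ell}$. Let the matrix $A$ of (7) have $r$ rows and columns $A^1,\dots,A^s$. Put

$$M=r+s,\qquad R=2^kM,\qquad\Delta=\mathrm{diag}(1,R,\dots,R).$$

Our instance of (Cov) has $C=I$ and uses the vectors

$$v_j=\theta\,\Delta A^j\quad(1\le j\le s),\qquad\text{together with}\qquad Me_2,\dots,Me_r.$$

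All numerators and denominators have magnitude $2^{O(mk)}$. This is $n^{O(1)}$, since $n\ge s\ge K\ge2^{mk}$.

**Output 1.** By (8), there is an $x$ with $Ax=e_1$ and $\|x\|_1\le\theta$. The vector $\zeta=x/\theta\in\mathbb R^s$ satisfies $\sum_{j\le s}\zeta_jv_j=e_1$ and $\|\zeta\|_1\le1$.

Use the weights clipped at $\varepsilon=M^{-2}$: give $v_j$ the weight $\max(\varepsilon,|\zeta_j|)$, and give each $Me_j$ the weight $\varepsilon$. By Lemma 4(i), the first family contributes at least $e_1e_1^\top$. The second contributes exactly $I-e_1e_1^\top$. Hence $\mathrm{OPT}\le1+M\varepsilon\le2$.

**Output 0.** We first build a bounded dual vector for (7). Let $f$ be as in Lemma 6, and let $y_i=B_i^\top f\in\{0,\pm1\}^d$.

By (6), the functional $Hz\mapsto\langle y_i,z\rangle$ on the range of $H$ has norm at most $\sqrt3\|y_i\|_2/D$ with respect to $\|\cdot\|_1$. By Hahn–Banach, there is $\lambda_i\in\mathbb R^D$ with

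$$H^\top\lambda_i=y_i,\qquad\|\lambda_i\|_\infty\le\sqrt3\,\|y_i\|_2/D\le1.$$

Let $F=(f,(\lambda_i)_i)\in[-1,1]^r$. Then $F_1=1$, and block $i$ of $A^\top F$ is

$$Hy_i+(DI-HH^\top)\lambda_i=D\lambda_i.$$

By (5), $\|A^\top F\|_\infty\le\sqrt3/(\Gamma\theta)$.

Now put $G=\Delta^{-1}F$. Then $\|G\|_2\ge G_1=1$, and

$$|\langle v_j,G\rangle|=\theta|\langle A^j,F\rangle|\le\frac{\sqrt3}\Gamma\quad(1\le j\le s),$$

$$|\langle Me_j,G\rangle|\le2^{-k}\le\frac1\Gamma\quad(2\le j\le r).$$

Testing the covering constraint on $G$ gives $1\le3\Gamma^{-2}\sum_jw_j$ for every feasible $w$. Thus $\mathrm{OPT}\ge\Gamma^2/3$, and we may take $\tau=2$ and $\tau'=\Gamma^2/3$. ∎

## 6. Consequences

*Proof of Corollary 3.* Uniform bounded fan-in circuits of polylogarithmic depth can be evaluated in polylogarithmic space [27]. So suppose that a polylogarithmic-space algorithm returns a number between $\mathrm{OPT}$ and $2^{(\log n)^{1-\delta}}\mathrm{OPT}$. On our instances, this number is less than $\tau'$ exactly when the circuit outputs 1.

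Run the algorithm, recomputing each bit of the instance when it is needed. Since $\log n=(\log N)^{O(1)}$, this decides the circuit value problem in polylogarithmic space. Hence $\mathsf P\subseteq\mathsf{polyL}$. Padding inputs to exponential length then gives $\mathsf{EXP}\subseteq\mathsf{PSPACE}$.

The instances of Theorem 1(a) are instances of (Mix) with $\log\omega=O(\log n)$. A width-independent parallel solver with any fixed $\epsilon$ has polylogarithmic depth on them. ∎

**The assumption is necessary.** For $C=I$, the reciprocal of the value of (Cov) is the maximum of $\lambda_{\min}(\sum_iw_iC_i)$ over the simplex. The ellipsoid method approximates it within a factor 2 in polynomial time. If $\mathsf P\subseteq\mathsf{polyL}$, each bit of its output is computable in polylogarithmic space. So covering SDPs with $C=I$ have a polylogarithmic-space 2-approximation **if and only if** $\mathsf P\subseteq\mathsf{polyL}$.

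**Randomized solvers.** The reductions themselves have polylogarithmic-depth circuits [27]. Given a bounded-error randomized solver of polylogarithmic depth, take a majority of polynomially many runs and fix the random bits. This gives non-uniform polylogarithmic-depth circuits for every problem in P.

**A quantitative form.** Taking $k=3m$ gives $\Gamma\to\infty$ and $\log n=O(\log^2N)$. So a constant-factor approximation of any problem above in space $2^{o(\sqrt{\log n})}$ would solve the circuit value problem in space $N^{o(1)}$.

**Reweighted least squares.** Consider any deterministic Kačanov-type scheme that uses numbers of polynomial bit length and updates its weights in uniform polylogarithmic depth. Each least-squares solve is in NC. So, unless $\mathsf P\subseteq\mathsf{polyL}$, no such scheme reaches a constant-factor approximation for general $\ell_p$ regression in polylogarithmically many iterations, for any $p$ in Theorem 2. This statement concerns general matrices, not the special matrices that arise from the $p$-Poisson equation.

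**Optimal row scaling.** The inner scaling problem studied in [9] asks to minimize the condition number of $\sum_iw_iu_iu_i^\top$ over $w\ge0$. It is also hard.

To see this, take all the vectors $v_i$ of an instance from Theorem 1(a), with value $\mathrm{OPT}$. Choose an integer $S=n^{O(1)}$ with $S\ge\max_i\|v_i\|_2$, and use the vectors $(v_i,S)$ and $(v_i,-S)$. Normalize the weights to sum to 1. The last diagonal entry shows that $\lambda_{\max}\ge S^2$, and the leading block shows that $\lambda_{\min}\le1/\mathrm{OPT}$. Splitting optimal covering weights equally between the two signs attains both bounds. So the optimal condition number is exactly $S^2\,\mathrm{OPT}$.
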